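\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\dm}{\mathfrak{m}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Best constant in the strong isoperimetric inequality]{The best constant in the strong quantitative isoperimetric inequality in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant in the strong quantitative isoperimetric inequality of Fusco and Julin in all sufficiently high dimensions. It is determined by two equal balls moving away from each other. In every dimension we obtain an explicit constant of optimal order. The same method gives the strong Wulff inequality with the sharp exponent for every surface tension, answering a question of Neumayer.
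\end{abstract}
\maketitle

\section{Introduction and statement of the results}

The stability of the isoperimetric inequality is by now well understood as far as exponents are concerned. Let $E\subset\R^n$, $n\ge2$, be a set of finite perimeter with $0<|E|=|B_r|<\infty$, and consider its {\it isoperimetric deficit}
$$
D(E):=\frac{P(E)-P(B_r)}{r^{n-1}}\,.
$$
After the work of Fuglede \cite{F} on nearly spherical sets, Fusco, Maggi and Pratelli \cite{FuMP} proved that $D(E)$ bounds the square of the $L^1$ distance of $E$ from a ball. Other proofs were found by Figalli, Maggi and Pratelli \cite{FMP}, using mass transportation, and by Cicalese and Leonardi \cite{CL}, using regularity theory.

Fusco and Julin \cite{FJ} showed that the deficit also controls the normal $\nu_E$ to the reduced boundary $\partial^*E$. Setting
$$
O_y(E):=\frac1{r^{n-1}}\int_{\partial^*E}\Bigl|\nu_E(x)-\frac{x-y}{|x-y|}\Bigr|^2d\Ha^{n-1}(x)\,,
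$$
their indices are
$$
A(E):=\min_{y\in\R^n}\Bigl\{\frac{|E\Delta B_r(y)|}{r^n}+O_y(E)^{1/2}\Bigr\},\qquad \beta(E)^2:=\frac12\min_{y\in\R^n}O_y(E)\,,
$$
and their theorem states that
\begin{equation}\label{FJ}
A(E)^2\le C(n)D(E),\qquad \beta(E)^2\le C(n)D(E)\,.
\end{equation}
The proof is by compactness and gives no information on $C(n)$. Hensel and Laux \cite{HL} recently gave a proof by calibrations, which yields the sharp constant for a related excess in the perturbative regime. Guerra, Machado and Ramos \cite{GMR} deduced a computable constant in \eqref{FJ} for confined sets of small deficit. To our knowledge, neither the best constants in \eqref{FJ} nor their order of growth in $n$ was known. Writing $\omega_n:=|B_1|$, we prove the following.

\begin{theorem}\label{mainthm}
There exists $n_0$ such that, if $n\ge n_0$, every set $E\subset\R^n$ of finite perimeter with $0<|E|<\infty$ satisfies
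\begin{equation}\label{main}
A(E)^2\le\frac{\bigl(2^{1/(2n)}+\sqrt{\omega_n/n}\,\bigr)^2}{2^{1/n}-1}\,D(E),\qquad
\beta(E)^2\le\frac{D(E)}{2-2^{1-1/n}}\,.
\end{equation}
In either inequality, equality holds only for balls. In no dimension $n\ge2$ can either constant be replaced by a smaller one.
\end{theorem}

The two constants are asymptotic to $n/\log2$ and $n/(2\log 2)$. They are approached by the union of two equal balls whose distance tends to infinity. We expect \eqref{main} to hold for all $n\ge2$, but we have not been able to prove this, and we do not compute $n_0$. The next result holds in every dimension.

\begin{theorem}\label{allthm}
Let $n\ge2$ and let $E\subset\R^n$ be a set of finite perimeter with $0<|E|<\infty$. Then
\begin{equation}\label{explicit}
\beta(E)^2\le 5400\,n\,D(E),\qquad A(E)\le\bigl(\sqrt2+12\sqrt{\omega_n}\,\bigr)\beta(E)\,.
\end{equation}
Moreover, there is an absolute constant $C$ such that, if $D(E)>0$,
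\begin{equation}\label{profile}
\beta(E)^2\le C\Bigl(1+\frac{n}{\log(2+\omega_n/D(E))}\Bigr)D(E)\,.
\end{equation}
\end{theorem}

Thus both best constants in \eqref{FJ} are of order $n$, while the ratio $\beta^2/D$ is bounded independently of $n$ when $D(E)\le e^{-n}\omega_n$. Estimate \eqref{profile} is optimal, up to the value of $C$, in the whole range $D(E)\le\omega_n/2$. This is seen from the inequality $\beta^2\ge D$ and from two distant balls with volume fractions $t\in[e^{-n},1/2]$ and $1-t$, for which $\beta^2$ and $D$ are comparable to $n\omega_nt$ and $\omega_nt\log(1/t)$.

Our argument uses no regularity theory, so it also applies to anisotropic perimeters. Let $K$ be a convex body with the origin in its interior, with support function $h$ and gauge $\|\cdot\|$, and let $P_K(E):=\int_{\partial^*E}h(\nu_E)\,d\Ha^{n-1}$. For $|E|=|K|$ set
$$
\delta_K(E):=\frac{P_K(E)}{n|K|}-1,\qquad
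\beta_K(E)^2:=\min_{y\in\R^n}\frac1{n|K|}\int_{\partial^*E}\Bigl(h(\nu_E)-\nu_E\cdot\frac{x-y}{\|x-y\|}\Bigr)d\Ha^{n-1},
$$
and extend these quantities to all volumes by scale invariance. Neumayer \cite{N} bounded $\beta_K^{4n/(n+1)}$ by the deficit and conjectured that the sharp exponent is $2$ for every $K$. She proved this for uniformly elliptic $C^2$ tensions and for polygons, and DeMason \cite{DM} proved it for polytopes.

\begin{theorem}\label{wulffthm}
Let $n\ge2$, and suppose that $\mathcal E\subset K\subset R\,\mathcal E$ for an ellipsoid $\mathcal E$ centered at the origin. Then every set $E$ of finite perimeter with $0<|E|<\infty$ satisfies
$$
\beta_K(E)^2\le Cn^3R^4\,\delta_K(E)\,,
$$
where $C$ is an absolute constant.
\end{theorem}

One can take $R=\sqrt n$ if $K=-K$, by John's theorem, and $R=n$ if the barycenter of $K$ is the origin \cite[Theorem 4.1]{KLS}. In these cases the constant depends only on $n$; we do not claim that its growth is optimal. Some condition on the position of the origin is necessary, see Example~\ref{example}.

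Let us describe the proofs. We start, as in \cite{FMP}, from the Brenier map $T$ between $E$ and the ball, and we regard $v(x)=x-T(x)$ as the center of $E$ as seen from $x$. Comparing $T$ with the transport of an arbitrary density on $E$, we show that $E$ satisfies a logarithmic Sobolev inequality with constant of order $1/n$, up to an error measure of mass about $D(E)/\omega_n$ (Proposition~\ref{LSI}). The use of transport to prove such inequalities goes back to Cordero-Erausquin \cite{CE}. Testing the inequality with Gaussian functions of $v$ gives Theorem~\ref{allthm}. It also shows that in high dimension $E$ splits into pieces, each lying in a ball of radius close to $1$, whose volume fractions have entropy at most about $D(E)/\omega_n$. A counterexample to \eqref{main} must then consist of two distant halves, and we exclude this by applying \eqref{profile} to each of them.

The last part follows the pattern of concentration-compactness, with the dimension as the diverging parameter. For dimension-dependent stability of the Sobolev and Gaussian logarithmic Sobolev inequalities, obtained by different methods, see \cite{DEFFL} and \cite{ELS}.

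\section{Preliminaries}

We refer to \cite{M} for sets of finite perimeter. The letter $C$ denotes absolute constants, matrices carry the Hilbert--Schmidt norm, and
$$q:=1-\frac1n\,.$$
Given $K$ as above and $E$ with $|E|=|K|$, we write $\nu=\nu_E$, $\delta=\delta_K(E)$, and
$$
\mu:=\frac{\mathcal L^n|_E}{|K|},\qquad \sigma:=\frac{\Ha^{n-1}|_{\partial^*E}}{n|K|}\,.
$$
Thus $\int h(\nu)\,d\sigma=1+\delta$, and the divergence theorem reads $\int\dv X\,d\mu=n\int X\cdot\nu\,d\sigma$. We also set
\begin{equation}\label{eta}
\eta_y(E):=1-q\int\frac{d\mu}{\|x-y\|}=\frac q{|K|}\int_{E\Delta(y+K)}\Bigl|1-\frac1{\|x-y\|}\Bigr|\,dx
\end{equation}
and $\eta(E):=\min_y\eta_y(E)\in[0,1]$. A minimum point is called a {\it center} of $E$. These notions are extended to all volumes by scaling.

As observed in \cite{FJ,N}, the divergence theorem gives $\beta_K^2=\delta+\eta$. When $K$ is the unit ball,
\begin{equation}\label{dictionary}
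D=n\omega_n\delta,\qquad O_y=2n\omega_n(\delta+\eta_y),\qquad \beta^2=n\omega_n(\delta+\eta)\,.
\end{equation}
Since $\int_G\|x-y\|^{-1}dx\le q^{-1}|K|^{1/n}|G|^q$ for every set $G$, the quantity $\eta$ is continuous under $L^1$ convergence. Every $E$ is an $L^1$ limit of smooth bounded open sets of the same volume whose perimeters $P_K$ converge to $P_K(E)$. Hence it suffices to prove bounds for $\eta$ in terms of $\delta$ for such sets.

The following lemma is a version of \cite[Proposition 1.2]{FJ} with explicit constants.

\begin{lemma}\label{tail}
If $|E|=|K|$, $y\in\R^n$ and $\lambda>1$, then
$$
\mu\bigl(E\setminus(y+\lambda K)\bigr)\le\frac{2\lambda}{\lambda-1}\,\eta_y,\qquad
\frac{|E\Delta(y+K)|}{|K|}\le12\sqrt{n\eta_y}\,.
$$
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eta} and $q\ge1/2$. For the second we may assume $0<n\eta_y\le1$. With $\lambda=1+\sqrt{\eta_y/n}$ we get $\mu(E\setminus(y+K))\le\lambda^n-1+4\sqrt{n\eta_y}\le6\sqrt{n\eta_y}$.
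\end{proof}

Our main tool is the following result, see \cite{B,Mc} and \cite[Section 2]{FMP}.

\begin{theorem}[Brenier, McCann]\label{brenier}
Let $g\ge0$ be bounded and compactly supported, with $\int g\,dx=|K|$. There is a convex function $\varphi:\R^n\to\R$ such that $\nabla\varphi\in K$ a.e.\ and $\det\nabla^2\varphi=g$ a.e.\ in $\{g>0\}$. Here $\nabla^2\varphi$ is the absolutely continuous part of the Hessian.
\end{theorem}

We use it in a regularized form.

\begin{lemma}\label{smooth}
Let $E$ be a smooth bounded open set with $|E|=|K|$, let $f$ be positive and continuous on $\R^n$ with $\int f\,d\mu=1$, and let $\eps>0$. There is a smooth map $S:\R^n\to K$ such that, on $\overline E$, the matrix $\nabla S$ is symmetric and positive definite and $\log\det\nabla S\ge\log f-\eps$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{brenier} to the restriction of $c_\tau f$ to the $\tau$-neighborhood of $E$, where the normalizing factor $c_\tau$ tends to $1$ as $\tau\to0$. Set $S=\nabla\varphi*k_\tau$, where $k_\tau$ is a mollifier supported in $B_\tau$. Then $S\in K$ and $\nabla S\ge\nabla^2\varphi*k_\tau$. Since $\det^{1/n}$ is monotone and concave, $(\det\nabla S)^{1/n}\ge(c_\tau f)^{1/n}*k_\tau$ on $\overline E$. It remains to take $\tau$ small.
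\end{proof}

For a symmetric positive definite matrix $M$, put $\Lambda(M):=\tr M-n-\log\det M$. If $\lambda>0$ and $d=\lambda-1-\log\lambda$, then $d\ge\frac12(\log\lambda)^2$ for $\lambda\ge1$ and $d\ge\frac12(1-\lambda)^2$ for $\lambda\le1$. In both cases $|\lambda-1|\le\sqrt{2d}+d$. Applying this to the eigenvalues we get
\begin{equation}\label{matrix}
|M-I|\le\sqrt{2\Lambda(M)}+\Lambda(M),\qquad \min\{|M-I|,|M-I|^2\}\le8\Lambda(M)\,.
\end{equation}
Finally, for $f\ge0$ let $\Ent(f):=\int f\log f\,d\mu-(\int f\,d\mu)\log\int f\,d\mu$. By Jensen's inequality,
\begin{equation}\label{support}
\Ent(f)\ge\log\frac1{\mu(\{f>0\})}\int f\,d\mu\,.
\end{equation}

\section{Proof of Theorems \ref{mainthm} and \ref{allthm}}

We begin with a construction that works for any $K\subset\overline B_R$, $R\ge1$. Let $E$ be a smooth bounded open set with $|E|=|K|$. Fix $\eps_0\in(0,1/2]$, let $T$ be the map given by Lemma~\ref{smooth} for $f=1$ and $\eps=\eps_0$, and set
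$$
s:=n\delta+\eps_0,\qquad v(x):=x-T(x),\qquad \dm:=(\dv T-n+\eps_0)\,\mu+n\bigl(h(\nu)-T\cdot\nu\bigr)\,\sigma\,.
$$
We have $\dv T-n+\eps_0\ge\Lambda(\nabla T)$ in $E$ and $T\cdot\nu\le h(\nu)$ on $\partial E$, so $\dm$ is a nonnegative measure. For every locally Lipschitz $f$, the divergence theorem gives
\begin{equation}\label{identity}
\int f\,d\dm=n\int f\,h(\nu)\,d\sigma-(n-\eps_0)\int f\,d\mu-\int\nabla f\cdot T\,d\mu\,.
\end{equation}
In particular $\dm$ has total mass $s$. Together with \eqref{matrix}, this yields
\begin{equation}\label{basic}
\int\min\{|\nabla v|,|\nabla v|^2\}\,d\mu\le8s,\qquad \int\bigl(h(\nu)-T\cdot\nu\bigr)\,d\sigma\le\frac sn\,.
\end{equation}

\begin{proposition}\label{LSI}
Let $f\ge0$ be locally Lipschitz on $\R^n$. Then
\begin{equation}\label{LSI1}
\Ent(f)\le\int f\,d\dm+2R\int|\nabla f|\,d\mu\,.
\end{equation}
If $K$ is the unit ball, then for every $\kappa\in(0,1]$
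\begin{equation}\label{LSI2}
\Ent(f)\le(1+\kappa)\int f\,d\dm+\int_{\{f>0\}}\min\Bigl\{\frac{24|\nabla f|^2}{\kappa nf},\,4|\nabla f|\Bigr\}\,d\mu\,.
\end{equation}
\end{proposition}

\begin{proof}
By approximation and homogeneity we may assume $f>0$ and $\int f\,d\mu=1$. Given $\eps>0$, take $S$ from Lemma~\ref{smooth} and set $w:=|S-T|$,
$$
X:=\int f\,d\dm,\qquad Y:=\int f\Lambda(\nabla S)\,d\mu+n\int f\bigl(h(\nu)-S\cdot\nu\bigr)d\sigma,\qquad J:=\int w|\nabla f|\,d\mu\,.
$$
Since $\dv S\ge n+\Lambda(\nabla S)+\log f-\eps$, an integration by parts gives
$$
\Ent(f)+Y\le\eps+n\int f\,h(\nu)\,d\sigma-n-\int\nabla f\cdot S\,d\mu\,.
$$
By \eqref{identity}, it follows that
\begin{equation}\label{compare}
\Ent(f)+Y\le\eps+X+J\,.
\end{equation}
As $Y\ge0$ and $w\le2R$, this proves \eqref{LSI1}.

Now let $K$ be the unit ball, so that $h(\nu)=1$ and $w\le2$. Using \eqref{identity} with $fw^2$ in place of $f$, we get
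$$
(n-\eps_0)\int fw^2\,d\mu\le n\int fw^2\,d\sigma+\int|\nabla(fw^2)|\,d\mu\,.
$$
On $\partial E$ we have
$$
w^2\le2|S-\nu|^2+2|T-\nu|^2\le4(1-S\cdot\nu)+4(1-T\cdot\nu)\,.
$$
In $E$, \eqref{matrix} gives $2w|M-I|\le w^2/4+12\Lambda(M)$ for $M=\nabla S$ and $M=\nabla T$. Hence
$$
|\nabla(fw^2)|\le2w|\nabla f|+\tfrac12fw^2+12f\bigl(\Lambda(\nabla S)+\Lambda(\nabla T)\bigr)\,.
$$
Since $n-\eps_0-\frac12\ge\frac n2$, these estimates imply
$$
n\int fw^2\,d\mu\le24(X+Y)+4J\,.
$$
Let $\Theta$ be the minimum appearing in \eqref{LSI2}. Young's inequality and $w\le2$ give $2w|\nabla f|\le\frac{\kappa n}{24}fw^2+\Theta$. Therefore $2J\le\kappa(X+Y)+\frac\kappa6J+\int\Theta\,d\mu$, and so $J\le\kappa(X+Y)+\int\Theta\,d\mu$. Inserting this in \eqref{compare} and letting $\eps\to0$, we obtain \eqref{LSI2}.
\end{proof}

The next lemma transfers information on $v$ from $E$ to its boundary.

\begin{lemma}\label{trace}
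For $y\in\R^n$ let $F_y:=\min\{1,|v-y|^2\}$. Then
$$
\int F_y\,h(\nu)\,d\sigma\le\frac32\int F_y\,d\mu+\frac{17R^2s}n\,.
$$
\end{lemma}

\begin{proof}
By \eqref{identity}, $n\int F_y\,h(\nu)\,d\sigma\le s+n\int F_y\,d\mu+R\int|\nabla F_y|\,d\mu$. Moreover,
$$
R|\nabla F_y|\le2R\sqrt{F_y}\,|\nabla v|\le F_y+2R^2\min\{|\nabla v|,|\nabla v|^2\}\,,
$$
and we conclude by \eqref{basic}.
\end{proof}

In the rest of this section $K$ is the unit ball. To show that $v$ is concentrated, we estimate the mutual information between $v$ and a Gaussian perturbation of $v$. The lower bound \eqref{info} below is known in information theory, see \cite{HO,KT}; we include its short proof.

\begin{lemma}\label{channel}
For $\rho>0$ let $\pi_\rho(x):=\int e^{-|v(x)-v(x')|^2/(8\rho^2)}\,d\mu(x')$. Then
$$
\int\log\frac1{\pi_\rho}\,d\mu\le2s+8s\max\Bigl\{\frac{24}{n\rho^2},\frac4\rho\Bigr\}\,.
$$
\end{lemma}

\begin{proof}
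For $z\in\R^n$ set $f_z(x):=(2\pi\rho^2)^{-n/2}e^{-|z-v(x)|^2/(2\rho^2)}$. For every $x$,
$$
\int f_z\,dz=1,\qquad\int\frac{|\nabla f_z|^2}{f_z}\,dz=\frac{|\nabla v|^2}{\rho^2},\qquad\int|\nabla f_z|\,dz\le\frac{|\nabla v|}\rho\,.
$$
Integrating \eqref{LSI2}, with $\kappa=1$, with respect to $z$ and using \eqref{basic}, we see that $\int\Ent(f_z)\,dz$ does not exceed the right hand side in the statement. It remains to show that
\begin{equation}\label{info}
\int\Ent(f_z)\,dz\ge\int\log\frac1{\pi_\rho}\,d\mu\,.
\end{equation}
Put $a_z:=\int f_z\,d\mu$ and $b_z:=\int\sqrt{f_z}\,d\mu$. Then
$$
\Ent(f_z)=\int f_z\log\frac{\sqrt{f_z}}{b_z}\,d\mu+\int f_z\log\frac{b_z\sqrt{f_z}}{a_z}\,d\mu\,.
$$
The last integral is nonnegative, by Jensen's inequality for the probability measure $f_z\mu/a_z$. For fixed $x$, Jensen's inequality for the probability measure $f_z(x)\,dz$ gives
$$
\int f_z(x)\log\frac{\sqrt{f_z(x)}}{b_z}\,dz\ge-\log\int b_z\sqrt{f_z(x)}\,dz=-\log\pi_\rho(x)\,.
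$$
This proves \eqref{info}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{allthm}}]
The second inequality in \eqref{explicit} follows from \eqref{dictionary} and Lemma~\ref{tail}, applied at a center of $E$. For the other two we may assume that $E$ is smooth and bounded and that $|E|=\omega_n$.

Since $x-y=T+(v-y)$ and $|\nu-u/|u||\le2|\nu-u|$ for every $u\ne0$, we have
$$
\Bigl|\nu-\frac{x-y}{|x-y|}\Bigr|^2\le8|\nu-T|^2+8F_y\le16(1-T\cdot\nu)+8F_y\,.
$$
Thus \eqref{basic} and Lemma~\ref{trace} yield, for every $y$,
\begin{equation}\label{reduce}
\delta+\eta\le6\int F_y\,d\mu+\frac{76s}n\,.
\end{equation}
Next, $\log(1/\pi_\rho)\ge1-\pi_\rho$ and $1-e^{-t/8}\ge\frac19\min\{1,t\}$ for $t\ge0$. Hence for each $\rho>0$ there is a point $y\in v(E)$ with
\begin{equation}\label{choice}
\int\min\Bigl\{1,\frac{|v-y|^2}{\rho^2}\Bigr\}\,d\mu\le9\int\log\frac1{\pi_\rho}\,d\mu\,.
\end{equation}
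For $\rho=1$, Lemma~\ref{channel} gives $\int F_y\,d\mu\le882s$, and so $\delta+\eta\le5400s$. Letting $\eps_0\to0$, we get \eqref{explicit}.

By \eqref{explicit}, it suffices to prove \eqref{profile} when $s$ is smaller than a suitable absolute constant. Take $\rho=s^{1/4}$ in \eqref{choice}. By Lemma~\ref{channel},
$$
\int\min\{\rho^2,|v-y|^2\}\,d\mu\le Cs\Bigl(s^{1/4}+\frac1n\Bigr)\,,
$$
and in particular $\mu(\{|v-y|>\rho\})\le C\sqrt s\le s^{1/4}$. The function $f:=\min\{1,(|v-y|-\rho)_+^2\}$ satisfies $|\nabla f|\le2\sqrt f\,|\nabla v|$. Therefore \eqref{support}, \eqref{LSI2} and \eqref{basic} give
$$
\frac14\log\frac1s\int f\,d\mu\le\Ent(f)\le Cs\,.
$$
Since $F_y\le2\min\{\rho^2,|v-y|^2\}+2f$, we deduce from \eqref{reduce} that
$$
\delta+\eta\le C\Bigl(\frac sn+\frac s{\log(1/s)}\Bigr)\,.
$$
Letting $\eps_0\to0$ and recalling that $n\delta=D/\omega_n$, we obtain \eqref{profile}.
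\end{proof}

We now describe the sets for which $n\delta$ is bounded but not necessarily small.

\begin{lemma}\label{clusters}
For every $\eps>0$ there is $n(\eps)$ with the following property. If $n\ge n(\eps)$, $|E|=\omega_n$ and $n\delta(E)\le2$, there are points $y_1,\dots,y_N$ and continuous functions $f_i\ge0$ such that $\sum_if_i\le1$, each $f_i$ vanishes outside $B_{1+\eps}(y_i)$, and the numbers $t_i:=\int f_i\,d\mu$ satisfy
$$
\sum_it_i\ge1-\eps,\qquad\sum_it_i\log\frac1{t_i}\le n\delta(E)+\eps\,.
$$
\end{lemma}

\begin{proof}
Let $\eps\le1/2$. We prove the statement for smooth bounded $E$ with $n\delta\le5/2$, with $6\eps$ in place of $\eps$, and with $N$ bounded in terms of $\eps$ only. The lemma then follows by approximation. Take $\eps_0=\eps$, so that $s\le3$.

If $\rho\le1$ and $n\ge1/\rho$, Lemma~\ref{channel} gives $\int\log(1/\pi_\rho)\,d\mu\le C_1/\rho$ with $C_1$ absolute. So the set $W:=\{x\in E:\pi_\rho(x)\ge e^{-C_1/(\rho\eps)}\}$ has $\mu(W)\ge1-\eps$. Fix $\rho=\rho(\eps)$ so small that
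$$
e^{-\eps^2/(8\rho^2)}\le\tfrac12e^{-C_1/(\rho\eps)}=:c(\eps)\,.
$$
By the definition of $\pi_\rho$, we then have $\mu(\{|v-v(x)|<\eps\})\ge c(\eps)$ for all $x\in W$. Hence a maximal $2\eps$-separated subset $\{y_1,\dots,y_N\}$ of $v(W)$ has $N\le1/c(\eps)$. Since $|x-v(x)|\le1$, the balls $B_{1+2\eps}(y_i)$ cover $W$.

Fix an integer $L=L(\eps)\ge1/(\eps c(\eps)^2)$. Divide $B_{1+3\eps}(y_i)\setminus B_{1+2\eps}(y_i)$ into $L$ concentric shells of width $\eps/L$, and choose one of them, $Z_i$, with $\mu(Z_i)\le1/L$. Let $\phi_i$ be the radial $(L/\eps)$-Lipschitz function equal to $1$ on the ball enclosed by $Z_i$ and to $0$ beyond $Z_i$. Set
$$
f_i:=\Bigl(\phi_i\prod_{j<i}(1-\phi_j)\Bigr)^2.
$$
Then $\sum_if_i\le1$ and $|\nabla f_i|^2\le4(NL/\eps)^2f_i$. Outside $Z:=\bigcup_iZ_i$ each $f_i$ takes only the values $0$ and $1$, and $\sum_if_i=1$ on $W\setminus Z$. Since $N\mu(Z)\le\eps$, we get $\sum_it_i\ge1-2\eps$ and $-\sum_i\int f_i\log f_i\,d\mu\le\eps$. Summing \eqref{LSI2} over $i$, with $\kappa=\eps$, we find
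$$
\sum_it_i\log\frac1{t_i}\le\eps+(1+\eps)s+\frac{96N^3L^2}{\eps^3n}\le n\delta+6\eps\,,
$$
provided $n$ is large in terms of $\eps$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{mainthm}}]
We normalize $|E|=\omega_n$ and set
$$
\delta_*:=2^{1/n}-1,\qquad c_n:=\frac1{2-2^q}=\frac{2^{1/n}}{2\delta_*},\qquad b_n:=\sqrt{\frac{\omega_n}n},\qquad\alpha_y:=\frac{|E\Delta B_1(y)|}{\omega_n}\,.
$$
If $\delta=0$, then $E$ is a ball and all the indices vanish. So, by \eqref{dictionary}, we have to show that for $n$ large and $\delta>0$
\begin{gather}
\delta+\eta<c_n\delta\,,\label{goal1}\\
\min_y\Bigl\{b_n\alpha_y+\sqrt{2(\delta+\eta_y)}\Bigr\}<\bigl(b_n+2^{1/(2n)}\bigr)\sqrt{\delta/\delta_*}\,.\label{goal2}
\end{gather}

Consider first the union of two balls of radius $2^{-1/n}$ whose distance tends to infinity. Then $\delta=\delta_*$, eventually $\alpha_y\ge1$ for all $y$, and $\eta\to1-2^{-q}$, so that $\delta+\eta\to2^{1/n}/2=c_n\delta_*$. This shows that the constants cannot be lowered in any dimension.

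Suppose now that \eqref{goal1} or \eqref{goal2} fails for a sequence of sets $E\subset\R^n$ with $\delta>0$ and $n\to\infty$. We omit the index of the sequence and pass to subsequences freely. All limits and all symbols $o(1)$ refer to this sequence.

\smallskip
\noindent\textbf{Step 1:} We claim that $n\delta\to s_*$ and $\eta\to\eta_*$, with
\begin{equation}\label{limit}
0<s_*\le2\eta_*\log2\,.
\end{equation}
Indeed, by the second inequality in \eqref{explicit} and since $\omega_n\to0$, the failure of either \eqref{goal1} or \eqref{goal2} implies $\delta+\eta\ge(1-o(1))c_n\delta$. As $c_n/n\to1/(2\log2)$, this gives $n\delta\le(2\log2+o(1))\eta$. On the other hand, by \eqref{profile}, any sequence of sets $G\subset\R^n$ satisfies
\begin{equation}\label{local}
\eta(G)\le o(1)\,n\delta(G)\qquad\text{if }n\to\infty\text{ and }n\delta(G)\to0\,.
\end{equation}
Hence $n\delta$ stays away from zero, and the claim follows.

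\smallskip
\noindent\textbf{Step 2:} We show that there are points $y_1,y_2$ such that
\begin{equation}\label{halves}
|y_1-y_2|\to\infty,\qquad\mu(B_2(y_i))\to\tfrac12\quad(i=1,2),\qquad n\delta\to\log2\,.
\end{equation}
Since $s_*\le2\log2<2$, we may apply Lemma~\ref{clusters} with $\eps\to0$ sufficiently slowly. Adding a zero function if necessary, assume $N\ge2$. Order the indices so that $t_1\ge t_2\ge\dots$, and let $t_1\to\tau_1$, $t_2\to\tau_2$. By \eqref{eta},
\begin{equation}\label{potential}
1-\eta\ge1-\eta_{y_1}\ge q\Bigl(\frac{t_1}{1+\eps}+\frac{t_2}{|y_1-y_2|+1+\eps}\Bigr)\,.
\end{equation}
Thus $0<\eta_*\le1-\tau_1$. The entropy bound in Lemma~\ref{clusters} and \eqref{limit} give $\tau_2>0$ and
\begin{equation}\label{chain}
\tau_1\log\frac1{\tau_1}+(1-\tau_1)\log\frac1{\tau_2}\le s_*\le2\eta_*\log2\le2(1-\tau_1)\log2\,.
\end{equation}

If $\tau_1<1/2$, the left hand side is at least $\log(1/\tau_1)$, because $\tau_2\le\tau_1$. If $1/2<\tau_1<1$, it is at least $-\tau_1\log\tau_1-(1-\tau_1)\log(1-\tau_1)$, because $\tau_2\le1-\tau_1$. Both these functions of $\tau_1$ agree with $2(1-\tau_1)\log2$ at $1/2$ and at $1$. The first is strictly convex and the second is strictly concave, so in both cases \eqref{chain} is violated.

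Therefore $\tau_1=1/2$, and then \eqref{chain} forces $\tau_2=1/2$, $s_*=\log2$ and $\eta_*=1/2$. Now \eqref{potential} implies $|y_1-y_2|\to\infty$, and \eqref{halves} follows.

\smallskip
\noindent\textbf{Step 3:} We cut $E$ into two pieces and show that the cost of the cut is negligible. Let $Z:=B_8(y_1)\setminus B_7(y_1)$ and $\zeta:=\mu(Z)$. By \eqref{halves}, $\zeta\to0$ and $Z$ is eventually at distance at least $7$ from both $y_1$ and $y_2$. By the coarea formula there is $r\in(7,8)$ such that $E_1:=E\cap B_r(y_1)$ and $E_2:=E\setminus B_r(y_1)$ satisfy
$$
P(E_1)+P(E_2)\le P(E)+2\omega_n\zeta\,.
$$
Set $m_i:=\mu(E_i)\to1/2$, $\delta_i:=\delta(E_i)$, $\eta_i:=\eta(E_i)$, and let $z_i$ be a center of $E_i$. Exchanging the indices if necessary, we assume $m_1\ge m_2$. With
$$
\delta_0:=m_1^q+m_2^q-1,\qquad\Delta:=\delta-\delta_0\,,
$$
the perimeter inequality becomes
\begin{equation}\label{cut}
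m_1^q\delta_1+m_2^q\delta_2\le\Delta+\frac{2\zeta}n\,.
\end{equation}
Since $n\delta_0\to\log2$, we have $n\Delta\to0$, and hence $n\delta_i\to0$. By \eqref{local}, $\eta_i\le o(1)\,n\delta_i$.

The ball with the same volume as $E_i$ has radius less than $1$, so Lemma~\ref{tail} gives $\mu(E_i\setminus B_2(z_i))\le4\eta_i\to0$. As $\mu(E_i\cap B_2(y_i))\to1/2$, the balls $B_2(z_i)$ and $B_2(y_i)$ eventually intersect. Then $B_2(z_i)$ does not meet $Z$, and consequently
$$
\zeta\le4(\eta_1+\eta_2)\le o(1)\,n(\delta_1+\delta_2)\,.
$$
The last term in \eqref{cut} can therefore be absorbed, and we obtain
\begin{equation}\label{slack}
0\le\delta_1+\delta_2\le3\Delta,\qquad\eta_1\le o(1)\,n\Delta\,.
\end{equation}

\smallskip
\noindent\textbf{Step 4:} We show that the point $y=z_1$ leads to a contradiction. For $m\in[1/2,1]$ let $d(m):=m^q+(1-m)^q-1$. Then
\begin{equation}\label{concave}
(c_n-1)d(m)\ge1-m^q,\qquad d(m)\ge2(1-m)\delta_*\,,
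\end{equation}
because in each inequality the difference of the two sides is concave and vanishes at $m=1/2$ and $m=1$.

Since $|E_2|>0$,
$$
1-\eta_y(E)>\frac q{\omega_n}\int_{E_1}\frac{dx}{|x-y|}=m_1^q(1-\eta_1)\ge m_1^q-\eta_1\,.
$$
Using \eqref{concave}, \eqref{slack} and $c_n\ge n/2$, we find that eventually
\begin{equation}\label{final}
\delta+\eta_y(E)<c_n\delta_0+\Delta+\eta_1\le c_n\Bigl(\delta-\frac\Delta2\Bigr)\,.
\end{equation}
In particular \eqref{goal1} holds.

Next, apply Lemma~\ref{tail} to $E_1$ with $\lambda=m_1^{-1/n}$. Since $n(\lambda-1)\to\log2$, we get $\mu(E_1\setminus B_1(y))\le Cn\eta_1$. As $2m_2\le1$, \eqref{concave} and \eqref{slack} give
$$
\alpha_y=2\mu(E\setminus B_1(y))\le2m_2+Cn\eta_1\le\sqrt{\delta_0/\delta_*}+n^2\Delta\,.
$$
Combining this with \eqref{final} and with $\delta_0\le\delta-\Delta/2$, we obtain
$$
b_n\alpha_y+\sqrt{2(\delta+\eta_y)}<\bigl(b_n+2^{1/(2n)}\bigr)\sqrt{\frac{\delta-\Delta/2}{\delta_*}}+b_nn^2\Delta\,.
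$$
Finally, $n\delta$ and $n\delta_*$ tend to $\log2<1$ and $nb_n\to0$, so that eventually
$$
\sqrt{\frac\delta{\delta_*}}-\sqrt{\frac{\delta-\Delta/2}{\delta_*}}\ge\frac\Delta{4\sqrt{\delta\delta_*}}\ge\frac{n\Delta}4\ge b_nn^2\Delta\,.
$$
Thus \eqref{goal2} holds as well, contrary to the choice of the sequence.
\end{proof}

\section{Proof of Theorem \ref{wulffthm}}

In this section we use only \eqref{basic}, \eqref{LSI1} and Lemma~\ref{trace}, which hold for every $K$.

\begin{proof}[\textbf{Proof of Theorem \ref{wulffthm}}]
The quantities $\delta_K(E)$ and $\beta_K(E)$ do not change if the same invertible linear map is applied to $K$ and $E$. So we may assume $B_1\subset K\subset\overline B_R$, which gives $1\le h(\nu)\le R$ and $|x|/R\le\|x\|\le|x|$. We also take $E$ smooth and bounded, with $|E|=|K|$.

Let $c_0>0$ be a small absolute constant. If $n^3R^4\delta\ge c_0$, the conclusion follows from $\eta\le1$. Otherwise we take $\eps_0$ so small that $n^2R^4s\le c_0$.

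\smallskip
\noindent\textbf{Step 1:} We find $y$ such that $\int F_y\,d\mu\le CR^2s$. Given $\xi\in\R^n$, let $m$ be a median of $\xi\cdot v$ with respect to $\mu$, and set
$$
f_\pm:=\min\{1,(\xi\cdot v-m)_\pm^2\},\qquad f:=f_++f_-\,.
$$
Adding \eqref{LSI1} for $f_+$ and $f_-$ and using \eqref{support}, we get
$$
\log2\int f\,d\mu\le s+4R\int\sqrt f\,|\nabla v\,\xi|\,d\mu\,.
$$
On $G:=\{|\nabla v|\le1\}$ we use $4R\sqrt f\,|\nabla v\,\xi|\le f/4+16R^2|\nabla v\,\xi|^2$, and elsewhere we use $f\le1$. It follows that
\begin{multline*}
\iint\min\bigl\{1,|\xi\cdot(v(x)-v(x'))|^2\bigr\}\,d\mu(x)\,d\mu(x')\le4\int f\,d\mu\\
\le Cs+CR^2\int_G|\nabla v\,\xi|^2\,d\mu+CR\int_{E\setminus G}|\nabla v\,\xi|\,d\mu\,.
\end{multline*}
Now average over a standard Gaussian vector $\xi$. The mean of $|\nabla v\,\xi|^2$ is $|\nabla v|^2$, and the mean of $\min\{1,|\xi\cdot u|^2\}$ is at least $\min\{1,|u|^2\}/C$. By \eqref{basic} we obtain $\iint F_{v(x')}(x)\,d\mu(x)\,d\mu(x')\le CR^2s$, which gives the required point $y$.

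\smallskip
\noindent\textbf{Step 2:} Put $r(x):=\|x-y\|$. We have $|r-1|\le1-\|T\|+|v-y|$ and $(1-\|T\|)h(\nu)\le h(\nu)-T\cdot\nu$. Hence Step 1, Lemma~\ref{trace} and \eqref{basic} give
\begin{equation}\label{Q}
Q:=\int\min\{1,(r-1)^2\}\,h(\nu)\,d\sigma\le CR^2s,\qquad\mu(\{r>2\})\le CR^2s\,.
\end{equation}
For a bounded Lipschitz function $w$ on $[0,\infty)$ define
$$
L(w):=\int w(r)\frac{(x-y)\cdot\nu}r\,d\sigma=\frac1n\int\Bigl(w'(r)+\frac{n-1}r\,w(r)\Bigr)d\mu\,,
$$
where the equality is the divergence theorem. Note that $|L(w)|\le R\int|w(r)|\,h(\nu)\,d\sigma$ and $L(1)=1-\eta_y$. We choose
$$
w_1(t):=\min\{t,2\},\qquad w_2(t):=\min\{q^{-n}t,\,t^{1-n}\},\qquad w_0:=1-qw_1-\frac{w_2}n\,.
$$
A direct computation gives
$$
1-L(w_1)\le\mu(\{r>2\}),\qquad L(w_2)=\theta:=\frac{|E\cap(y+qK)|}{|qK|}\le1\,.
$$
The three functions are bounded by an absolute constant. On $(q,2)$ we have $|w_0''|+|w_1'-w_2'|\le Cn$, while $w_0$, $w_0'$ and $w_1-w_2$ vanish at $t=1$. Since $1-q=1/n$, it follows that for all $t\ge0$
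$$
|w_0(t)|\le Cn^2\min\{1,(t-1)^2\},\qquad|w_1(t)-w_2(t)|\le Cn\min\{1,|t-1|\}\,.
$$
The first bound and \eqref{Q} yield
\begin{equation}\label{almost}
\eta_y=q\bigl(1-L(w_1)\bigr)+\frac{1-\theta}n-L(w_0)\le Cn^2R^3s+\frac{1-\theta}n\,.
\end{equation}
The second bound and the Cauchy--Schwarz inequality yield, if $c_0$ is small enough,
$$
1-\theta=1-L(w_1)+L(w_1-w_2)\le CR^2s+CnR\sqrt{(1+\delta)Q}\le\frac12\,.
$$

\smallskip
\noindent\textbf{Step 3:} It remains to improve the estimate of $1-\theta$. Let $U:=E\cap(y+qK)$. The Wulff inequality $P_K(U)\ge n|K|^{1/n}|U|^q$ and the divergence theorem give
$$
q^{n-1}(\theta^q-\theta)\le\frac1{n|K|}\int_{\partial^*U}\Bigl(h(\nu_U)-\frac{(x-y)\cdot\nu_U}q\Bigr)d\Ha^{n-1}.
$$
On the part of $\partial^*U$ lying in $y+q\,\partial K$, the integrand vanishes a.e. On the remaining part, which lies in $\partial E\cap\{r<q\}$, it is at most $2R\,h(\nu)$. So the right hand side is at most $2Rn^2Q$.

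Since $q^{n-1}\ge1/e$, $\theta^q-\theta\ge\theta(1-\theta)/n$ and $\theta\ge1/2$, we conclude that $(1-\theta)/n\le Cn^2R^3s$. Inserting this in \eqref{almost} and letting $\eps_0\to0$, we get $\eta\le Cn^3R^3\delta$. This completes the proof.
\end{proof}

Unlike $\delta_K$, the index $\beta_K$ changes when $K$ is translated. We end by showing that this cannot be ignored.

\begin{example}\label{example}
Let $K_0:=\{x:|x_i|\le x_n\le1\text{ for }i<n\}$, a pyramid with its apex at the origin, and let $E_t:=K_0+[-t,t]e_1$. Then $n|K_0|=2^{n-1}$ and $|E_t|=(1+t/q)|K_0|$. Only the top face of $E_t$ contributes to $P_{K_0}$, so $P_{K_0}(E_t)=(1+t)\,n|K_0|$. Hence $\delta_{K_0}(E_t)=O(t^2)$.

The gauge of $K_0$ equals $x_n$ on the cone $\Gamma$ generated by $K_0$, and is infinite elsewhere. For any $y$ and any $z\in(0,1)$ with $z>y_n$, the section of $E_t\cap(y+\Gamma)$ at height $z$ has measure at most $2(z-y_n)(2z)^{n-2}$. Therefore
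$$
(n-1)\int_{E_t}\frac{dx}{\|x-y\|}\le(n-1)\int_0^12(2z)^{n-2}\,dz=n|K_0|\,,
$$
and so $\beta_{K_0}(E_t)^2\ge t(1+t/q)^{-q}$.

Now let $K_\eps:=K_0-\eps e_n$, which has the origin in its interior for $0<\eps<1$. The deficit does not depend on $\eps$. Moreover, the formula
$$
\int_E\frac{dx}{\|x-y\|}=\int_0^\infty|E\cap(y+\lambda K)|\,\frac{d\lambda}{\lambda^2}
$$
shows that $\beta_{K_\eps}(E_t)\to\beta_{K_0}(E_t)$ as $\eps\to0$. Consequently, for $n\ge2$ and $0<p<4$, no inequality $\beta_K^p\le C(n)\delta_K$ holds uniformly over all positions of the origin in $K$. In particular, the independence of the constant from the surface tension stated in \cite[Theorem 1.1]{N} should also be understood with a normalization of the origin.
\end{example}

\end{document}
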